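\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ent}{H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[The sharp rate for singularity over finite fields]{The Sharp Exponential Rate for Singularity of Random Matrices over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

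\begin{document}

\begin{abstract}
Let $A$ be an $n\times n$ matrix over $\F_q$ with independent entries, none of which lies in a coset of a proper additive subgroup with probability above $1-\alpha$. For fixed $\alpha$ we prove that the probability that $A$ is invertible differs from $\prod_{k\ge1}(1-q^{-k})$ by at most $(1-\alpha+o(1))^n$, uniformly in $q$ and in the laws of the entries. The base $1-\alpha$ is best possible. The estimate holds for the whole distribution of the corank, and extends to sparse matrices down to the threshold $\alpha\sim\log n/n$. It follows that a complex matrix with independent entries whose atoms are at most $\rho$ is singular with probability at most $(\rho+o(1))^n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F_q$ be a finite field of characteristic $p$ and let $0<\alpha<1$. Following Maples \cite{Map}, call a random element $\xi$ of $\F_q$ \emph{$\alpha$-dense} if
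\[
\PP(\xi\in z+H)\le 1-\alpha
\]
whenever $z\in\F_q$ and $H$ is a proper additive subgroup. The corank of a large uniformly random square matrix over $\F_q$ has the limiting law
\[
P_q(r):=\frac1{\abs{\GL_r}}\prod_{k>r}(1-q^{-k}),\qquad \GL_r:=\GL(r,\F_q).
\]
The main theorem of \cite{Map} says that an $n\times n$ matrix with iid $\alpha$-dense entries is invertible with probability $P_q(0)+O(e^{-c\alpha n})$, where $c>0$ is small and unspecified. We determine the best exponential rate in this theorem.

\begin{theorem}\label{thm:main}
For every $0<\eps<1$ there is a constant $C_\eps$ with the following property. Let $n\ge1$, let $q$ be a prime power and let $0<\alpha\le1-\eps$. If $A$ is an $n\times n$ matrix over $\F_q$ with independent $\alpha$-dense entries, not necessarily identically distributed, then
\[
\sum_{r\ge0}\abs{\PP(\corank A=r)-P_q(r)}\le C_\eps\, n\,(1-\alpha)^{(1-\eps)n}.
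\]
In particular,
\[
\PP(A\text{ is non-singular})=\prod_{k=1}^\infty(1-q^{-k})+O_\eps\bigl(n(1-\alpha)^{(1-\eps)n}\bigr).
\]
\end{theorem}

Convergence over a fixed field goes back to Charlap, Rees and Robbins \cite{CRR} and to Kahn and Koml\'os \cite{KK}. The argument of \cite{Map} was corrected and recast by Nguyen and Paquette \cite{NP}; see also \cite{LMN,NW}. Eberhard \cite[Theorem 1.3]{Ebe} extended it, for fixed $\alpha$, to entries that are not identically distributed, again with an unspecified $c$. For a fixed iid law over a fixed finite local ring, Lvov \cite{Lvo} obtained an explicit exponential rate, with a constant depending on the law and the ring. For sparse matrices over a fixed prime field, Lee \cite{Lee} proved convergence when $\alpha\ge c\log n/n$ with $c>1$; see also \cite{JLY}. Theorem~\ref{thm:main} reaches this threshold with a rate and uniformly in $q$. Since $\alpha$ may always be decreased, it gives the error $O_\eps(ne^{-(1-\eps)\alpha n})$ for all $0<\alpha<1$.

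The bound is optimal apart from $\eps$. Let $\mu$ be the law on $\F_p$ with mass $1-\alpha>1/p$ at zero and the remaining mass spread evenly. If all entries have law $\mu$, there is a zero column with probability at least $\frac12\min(1,n(1-\alpha)^n)$, whereas $P_p(0)\to1$ as $p\to\infty$. (For this reason the estimate in \cite{Map} must be read with $\alpha n/\log n$ large.) The base cannot be improved for a fixed prime either. If one column has entries of law $\mu$ and the others are uniform, then $A$ is invertible with probability exactly $(1-(1-\alpha)^n)\prod_{k<n}(1-p^{-k})$.

Uniformity in $q$ lets us pass to characteristic zero.

\begin{theorem}\label{thm:complex}
Let $0<\alpha\le1-\eps$ and let $A$ be an $n\times n$ matrix with independent complex entries, none of which takes any one value with probability above $1-\alpha$. Then
\[
\PP(A\text{ is singular})\le C_\eps\,n\,(1-\alpha)^{(1-\eps)n}.
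\]
\end{theorem}

For random signs, exponential bounds were proved by Kahn, Koml\'os and Szemer\'edi \cite{KKS} and by Tao and Vu \cite{TV06,TV07}, and Tikhomirov \cite{Tik} found the sharp base $1/2$. For a fixed finitely supported real iid law, Jain, Sah and Sawhney \cite{JSS} and Hu, Song and Wu \cite{HSW} have determined the exact asymptotics, which are finer than Theorem~\ref{thm:complex} in that case. For independent entries with differing laws on a set of bounded size, Bourgain, Vu and Wood \cite{BVW} obtained the base $\sqrt{1-\alpha}$. Under the hypothesis on atoms alone, an exponential bound is known \cite{HKS,Pol}. Theorem~\ref{thm:complex} gives the optimal base with no condition on supports or moments.

The sharp results over the reals round a normal vector to a lattice, a step with no evident counterpart for arbitrary laws on $\F_q$. We return instead to the swapping method of \cite{KKS,TV06} and to the four classes of subspaces used in \cite{Map}. The main new step concerns subspaces $V$ that capture a column unusually often. We generate a large part of $V$ by sampling points from linearly many of its slices. The points sampled from each slice span an affine subspace of large mass. We show that unconditioned points rarely do this, so that there are few such $V$. The second step is to compute moments of the kernel over well-behaved subspaces only. This keeps cancellation that is lost when errors are estimated one column at a time. It builds on the M\"obius inversion of \cite{CRR} and the moment method of Wood \cite{Woo}. Other borrowed ideas are credited where they appear.

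We do not treat the distribution of the non-zero values of the determinant, also studied in \cite{Map}, or the weaker subfield hypothesis of \cite{KK}.

\section{Reduction of Theorem~\ref{thm:main} to Littlewood--Offord estimates}\label{sec:red}

It is enough to take $\eps\le1/100$ and to prove the theorem with $1-6\eps$ in the exponent. Put
\[
\rho:=1-\alpha,\quad L:=n\log(1/\rho),\quad \tau:=\rho^{(1-\eps)n},\quad x:=n\rho^{(1-4\eps)n},\quad y:=n\rho^{(1-5\eps)n}.
\]
All constants, named or implied, depend only on $\eps$, and $o(1)$ refers to $n\to\infty$ with $\eps$ fixed. Since $\rho\ge\eps$, we may assume that $n$ is large and that $n\rho^{(1-6\eps)n}\le1$. Then $\log n\le L\le\alpha n/\eps$, so
\[
\alpha n\to\infty,\qquad \eps^n\le\tau\le x/n,\qquad x=o(y),\qquad y=o(1).
\]
Choose $0<\delta\le\eps/10$ so small that, with $b:=\lfloor\delta n/8\rfloor\ge\delta n/10$ and $s:=8b$,
\[
\Theta:=\sum_{i\le2s}\binom ni\le e^{\eps^2n/8}.
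\]
Let $\eta:=(\eps/2)^{2/\delta}$, so that $2^n\eta^s\le\tau$. A large constant $D$ will be fixed in Section~\ref{sec:unsat}. Let $k_0$ be the least positive integer with $q^{-\binom{k_0+1}2}\le y$. Then
\begin{equation}\label{eq:k0}
k_0=O(\sqrt L),\qquad q^k\le1/y\quad(0\le k<k_0).
\end{equation}

Fix a non-trivial additive character $\chi$ of $\F_q$. For $S\subseteq[n]$, write $\F_q^S$ for the space of vectors supported on $S$, and $X_S$ or $X|_S$ for the projection of a vector $X$ to it. A \emph{flat} is an affine subspace. Let $X_1,\dots,X_n$ be the columns of $A$, let $W_\ell:=\langle X_{\ell+1},\dots,X_n\rangle$ and let $W:=W_0$. For a subspace $V\le\F_q^n$ of codimension $k$ and $T\subseteq[n]$, set
\[
\pi(V):=\max_j\PP(X_j\in V),\qquad \Delta_T(V):=\max_{j,z}\abs{q^k\PP(X_j|_{T^c}\in z+V)-1},
\]
and write $\Delta:=\Delta_\emptyset$ and $\Delta^*:=\max_{\abs T\le s}\Delta_T$. We adapt the classification of \cite{Map} as follows.
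\begin{description}
\item[sparse] Some non-zero vector orthogonal to $V$ has at most $s$ non-zero coordinates.
\item[unsaturated] $V$ is not sparse, and $\pi(V)>\max(Dq^{-k},\tau)$.
\item[saturated] $\Delta(V)\le\eta$.
\item[semi-saturated] None of the above holds.
\end{description}
A subspace containing a saturated subspace is saturated, because its cosets are unions of cosets of the smaller one.

Let $Z_k$ count the saturated subspaces of codimension $k$ containing $W$; thus $Z_0=1$. Let $\mathcal G$ be the event that $W$ is saturated and $\codim W<k_0$. If $\codim W=c$, then
\begin{equation}\label{eq:Z}
Z_k\le\binom ck_q\le4q^{k(c-k)},
\end{equation}
and the first inequality is an equality on $\mathcal G$.

\begin{proposition}\label{prop:univ}
For $0\le k<k_0$ we have
\[
\text{\rm(a)}\quad \E Z_k=\frac{1+O(q^kx)}{\abs{\GL_k}},\qquad\qquad
\text{\rm(b)}\quad q^{\binom k2}\,\E[Z_k1_{\mathcal G^c}]\le e^{O(\sqrt L)}y.
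\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m_k:=\E[Z_k1_{\mathcal G}]$, which vanishes for $k\ge k_0$. M\"obius inversion on the lattice of subspaces gives
\[
\PP(\mathcal G,\ \corank A=r)=\sum_{k\ge r}(-1)^{k-r}q^{\binom{k-r}2}\binom kr_q m_k.
\]
We have $\abs{\GL_k}=\binom kr_qq^{r(k-r)}\abs{\GL_r}\abs{\GL_{k-r}}$. Hence, if every $m_k$ is replaced by $1/\abs{\GL_k}$, Euler's identity turns the right side into
\[
\frac1{\abs{\GL_r}}\sum_{i\ge0}\frac{(-q^{-r})^i}{(q-1)\cdots(q^i-1)}=P_q(r).
\]
The coefficient of $m_k$ is at most $4q^{\binom k2-\binom r2}$ in absolute value, and $\abs{\GL_k}\ge q^{k^2}/4$. Therefore
\[
\sum_r\abs{\PP(\corank A=r)-P_q(r)}\le\PP(\mathcal G^c)+O\Bigl(\sum_{k\ge0}q^{\binom k2}\Bigl\lvert m_k-\frac1{\abs{\GL_k}}\Bigr\rvert\Bigr).
\]
The terms with $k\ge k_0$ sum to $O(y)$. By Proposition~\ref{prop:univ}, $\PP(\mathcal G^c)$ and each remaining term are at most $e^{O(\sqrt L)}y$. The total is at most $e^{\eps L}y=n\rho^{(1-6\eps)n}$.
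\end{proof}

To prove the proposition, let $\mathcal S$ be the event that $W_s$ is sparse, and $\mathcal U$ the event that some set of columns spans an unsaturated subspace. Since $W_s\le W$,
\begin{equation}\label{eq:four}
\mathcal G^c\subseteq\mathcal S\cup\{W\text{ semi-saturated},\ \codim W<k_0\}\cup\mathcal U\cup\{\codim W\ge k_0\}.
\end{equation}
We take these events in turn, using two standard tools.

\begin{lemma}[Odlyzko \cite{Odl}]\label{lem:odl}
A vector with independent coordinates, each having atoms at most $\beta$, lies in a given flat of codimension $m$ with probability at most $\beta^m$.
\end{lemma}

\begin{proof}
On the flat, some $m$ coordinates are functions of the others. Condition on the others.
\end{proof}

\begin{lemma}[Littlewood--Offord]\label{lem:lo}\leavevmode
\begin{enumerate}
\item[(i)] Suppose $\alpha\le1/2$. A sum of $t$ independent elements of a finite abelian group, each having atoms at most $\rho$, has atoms at most $\frac12(1+e^{-2\alpha t})\le1-\alpha t+\alpha^2t^2$.
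\item[(ii)] Let $X\in\F_q^m$ have independent $\alpha$-dense coordinates, let $S\subseteq[m]$, and let $H$ be an additive subgroup of $\F_q^m$. Suppose every $w\ne0$ with $\chi(w\cdot H)=\{1\}$ has at least $t$ non-zero coordinates in $S$. Then for all $z$,
\[
\PP(X_S\in z+H)\le[\F_q^m:H]^{-1}+O((\alpha t)^{-1/2}).
\]
\item[(iii)] For $\kappa>0$ there is $t=t(\kappa,\eps)$ such that a sum of at least $t$ independent $\alpha$-dense elements has atoms at most $\max(q^{-1/(1+\kappa)},\rho^{1/\kappa})$.
\end{enumerate}
\end{lemma}

This lemma and Lemmas~\ref{lem:inverse}, \ref{lem:flats} and~\ref{lem:periods} below are proved in Section~\ref{sec:lo}.

\subsection{Sparse subspaces}

Write $\nu(M):=\dim\ker M$. Call a matrix $M$ with at least one column \emph{full} if no coordinate vanishes identically on $\ker M$. Equivalently, its row space contains no standard basis vector. A full matrix has $\nu(M)\ge1$.

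Let $M$ be an $m\times t$ matrix with independent $\alpha$-dense entries, where $n-s\le m\le n$ and $t\le s$. Suppose each row has probability at most $\beta\le1$ of lying in any given subspace that contains no standard basis vector. If $\nu(M)=a$, then some $t-a$ rows span the row space, and at least $n-2s\ge(1-\eps)n+\eps n/2$ other rows fall into it. By Lemma~\ref{lem:odl},
\begin{equation}\label{eq:full}
\PP(M\text{ full},\ \nu(M)=a)\le\Theta\min(\rho^a,\beta)^{n-2s}\le\Theta\,\tau^a\beta^{\eps n/2}.
\end{equation}

\begin{proposition}\label{prop:sparse}
Let $M$ be an $m\times n$ matrix with independent $\alpha$-dense entries, where $n-s\le m\le n$, and let $M_J$ consist of the columns indexed by $J$. For $1\le Q\le1/y$,
\[
\sum_{1\le\abs J\le s}\E\bigl[Q^{\nu(M_J)}1_{M_J\text{ full}}\bigr]=O(Qx).
\]
\end{proposition}

\begin{proof}
Let $t=\abs J$. Modulo a subspace containing no standard basis vector, a row of $M_J$ is a sum of $t$ independent terms with atoms at most $\rho$.

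If $\alpha t>\eps$, we may take $\beta=1-\eps/2$ in \eqref{eq:full}. This follows from Lemma~\ref{lem:lo}(i) when $\alpha\le1/2$, and from $\rho<1/2$ otherwise. Such sets $J$ contribute at most $\Theta^2e^{-\eps^2n/4}\sum_{a\ge1}(Q\tau)^a=O(Q\tau)$.

If $\alpha t\le\eps$, reveal the rows of $M_J$ in order. While their span contains no standard basis vector, the next row enlarges it with probability at least $(1-\eps)\alpha t$, by Lemma~\ref{lem:lo}(i). Hence
\[
\eps^t\,\PP(M_J\text{ full})\le\E\bigl[\eps^{\operatorname{rank}M_J}1_{M_J\text{ full}}\bigr]\le\bigl(1-(1-\eps)^2\alpha t\bigr)^m\le\rho^{(1-4\eps)nt}.
\]
The last step uses $m\ge(1-\eps)n$ and $\alpha\ge(1-\eps)\log(1/\rho)$, which holds as $\alpha\le\eps$. Since $Qx=o(1)$, these sets contribute at most $\sum_{t\ge1}(Qx/\eps)^t=O(Qx)$.
\end{proof}

Apply this with $Q=1$ to the transpose $M$ of $[X_{s+1}\cdots X_n]$, and let $\mathcal S_T$ be the event that $M_T$ is full. This event depends only on the rows of $A$ indexed by $T$. It occurs if $T$ is the support of a non-zero vector orthogonal to $W_s$. Thus
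\begin{equation}\label{eq:ST}
\mathcal S\subseteq\bigcup_{1\le\abs T\le s}\mathcal S_T,\qquad \sum_{1\le\abs T\le s}\PP(\mathcal S_T)=O(x).
\end{equation}

\subsection{Saturated and semi-saturated subspaces}

Let $1\le k<k_0$ and let $\Phi$ be a uniformly random $k\times n$ matrix. Put
\[
\Delta_T(\Phi):=\max_{j,g}\abs{q^k\PP(\Phi X_j|_{T^c}=g)-1},
\]
where $\Phi$ is held fixed in the probability, and define $\Delta(\Phi)$ and $\Delta^*(\Phi)$ as before. If $\Phi$ has rank $k$, these agree with the values for $\ker\Phi$; otherwise they are at least $1$. Each subspace of codimension $k$ is the kernel of $\abs{\GL_k}$ matrices.

Let $Y_1,\dots,Y_t$ be independent random vectors forming the columns of a matrix $M$, and let $g_1,\dots,g_t\in\F_q^k$. Then
\begin{equation}\label{eq:dual}
\Bigl\lvert\E_\Phi\prod_{i=1}^t\bigl(q^k\PP(\Phi Y_i=g_i)-1\bigr)\Bigr\rvert\le\E\bigl[q^{k\nu(M)}1_{M\text{ full}}\bigr].
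\end{equation}
Indeed, the $i$th factor is $\sum_{u_i\ne0}\E\chi(u_i\cdot(\Phi Y_i-g_i))$. Averaging over $\Phi$ leaves only the terms with $Mu=0$, where $u$ is the $t\times k$ matrix with rows $u_i$. There are at most $q^{k\nu(M)}$ such $u$, and there are none without a zero row unless $M$ is full.

\begin{lemma}[Inverse theorem]\label{lem:inverse}
For $1\le k<k_0$ we have
\[
\E_\Phi\bigl[(1+\Delta^*)^s1_{\Delta^*>\eta}\bigr]\le\tau/\Theta,
\]
and there are at most $\tau D^{-n}q^{kn}/\abs{\GL_k}$ semi-saturated subspaces of codimension $k$.
\end{lemma}

Let $Z_k^*\le Z_k$ count the subspaces $V\supseteq W$ of codimension $k$ with $\Delta^*(V)\le\eta$. Fix $T$ with $\abs T\le s$, and condition on the rows $A^T$ of $A$ indexed by $T$. Put $d_j(\Phi):=q^k\PP(\Phi X_j=0\mid A^T)-1$, so that $\abs{d_j}\le\Delta_T$. The columns are still independent, so
\[
\abs{\GL_k}\,\E[Z_k^*\mid A^T]=\E_\Phi\Bigl[1_{\Delta^*\le\eta}\prod_{j=1}^n(1+d_j)\Bigr]=\sum_{J\subseteq[n]}\E_\Phi\Bigl[1_{\Delta^*\le\eta}\prod_{j\in J}d_j\Bigr].
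\]
The terms with $\abs J>s$ contribute at most $2^n\eta^s\le\tau$. By Lemma~\ref{lem:inverse}, removing the indicator from the other terms changes the sum by at most $\tau$. The empty set then contributes $1$. To the rest we apply \eqref{eq:dual}, whose right side can only increase when the rows in $T$ are deleted. By Proposition~\ref{prop:sparse} with $Q=q^k$, they contribute $O(q^kx)$. Thus
\begin{equation}\label{eq:cond}
\E[Z_k^*\mid A^T]=\frac{1+O(q^kx)}{\abs{\GL_k}}.
\end{equation}
For $T=\emptyset$ the same computation works with $1_{\Delta\le\eta}$, since $\Delta>\eta$ implies $\Delta^*>\eta$. This proves Proposition~\ref{prop:univ}(a).

Combining (a), \eqref{eq:cond} and \eqref{eq:ST}, we obtain
\begin{equation}\label{eq:b1}
q^{\binom k2}\E[Z_k1_{\mathcal S}]\le q^{\binom k2}\Bigl(\E[Z_k-Z_k^*]+\sum_T\E[Z_k^*1_{\mathcal S_T}]\Bigr)=O(x).
\end{equation}
For $k=0$ the same bound follows from \eqref{eq:ST} alone.

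A semi-saturated $V$ of codimension $1\le c<k_0$ has $\pi(V)\le Dq^{-c}$, because $q^{-c}\ge\tau$. So $\PP(W=V)\le D^nq^{-cn}$. For $0\le k<k_0$, Lemma~\ref{lem:inverse} and \eqref{eq:Z} now give
\begin{equation}\label{eq:b2}
q^{\binom k2}\E[Z_k;\ W\text{ semi-saturated},\ \codim W<k_0]\le\sum_{c\ge1}\frac{4q^{\binom c2}\tau}{\abs{\GL_c}}=O(\tau).
\end{equation}

\subsection{Unsaturated subspaces}\label{sec:unsat}

This is the main part of the proof.

\begin{proposition}\label{prop:unsat}
If $D$ is large enough, then for every $I\subseteq[n]$ the probability that $(X_j)_{j\in I}$ is a basis of an unsaturated subspace is at most $(\eps/6)^n$.
\end{proposition}

We first record the consequence we need. Suppose $\mathcal U$ occurs and $Z_k>0$. Then there are $I\subseteq I'$ indexing bases of an unsaturated subspace and of $W$. Moreover $\pi(W)\le2q^{-k}$, and the $c=n-\abs{I'}$ other columns lie in $W$. There are at most $3^n$ pairs $I\subseteq I'$, so by \eqref{eq:Z},
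\begin{equation}\label{eq:b3}
q^{\binom k2}\E[Z_k1_{\mathcal U}]\le q^{\binom k2}\,3^n(\eps/6)^n\max_{c\le n}\,4q^{k(c-k)}(2q^{-k})^c\le4\tau.
\end{equation}

Fix one column law. Let $X=(\xi_1,\dots,\xi_n)$ and $X'=(\xi_1',\dots,\xi_n')$ be independent vectors with that law, and fix a power of two $N\ge1$. Let $\mathcal V$ be the family of unsaturated $V$ with
\[
1/N\le\PP(X\in V)=\pi(V)<2/N.
\]
If $V\in\mathcal V$ has codimension $k$, then
\begin{equation}\label{eq:N}
N<2/\tau\le2\eps^{-n},\qquad q^k>DN/2.
\end{equation}
In particular, $O(n^2)$ such families contain all the unsaturated subspaces. We measure their size by fractional covers, in the spirit of Talagrand \cite{Tal}.

\begin{definition}
The \emph{cost} of $\mathcal V'\subseteq\mathcal V$ is the least value of $\sum_U\omega(U)$, where $\omega$ ranges over the non-negative functions on subspaces satisfying
\[
\sum_{U\le V}\omega(U)N^{\dim U}\ge1\qquad\text{for all }V\in\mathcal V'.
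\]
\end{definition}

Cost is subadditive under unions. The next lemma is a form of the exchange argument of \cite{KKS,TV06}.

\begin{lemma}[Swapping]\label{lem:swap}
The probability that $(X_j)_{j\in I}$ is a basis of a member of $\mathcal V$ is at most $4^n$ times the cost of $\mathcal V$.
\end{lemma}

\begin{proof}
Let $U\le V$ have dimension $d$. Any basis of $V$ has $d$ members that can be replaced by a basis of $U$. By independence,
\[
\PP\bigl((X_j)_{j\in I}\text{ is a basis of }V\bigr)\le(2/N)^d\sum_{I'\subseteq I}\PP\bigl(U+\langle X_j:j\in I'\rangle=V\bigr).
\]
Multiply by $\omega(U)N^d$ and sum over all pairs $U\le V$ with $V\in\mathcal V$. For fixed $U$ and $I'$, the events on the right are disjoint as $V$ varies.
\end{proof}

We shall split $\mathcal V$ into three parts, each of cost at most $(\eps/25)^n$. As $4/25<1/6$, this proves Proposition~\ref{prop:unsat}.

The covers come from sampling. A \emph{search} in $V$ is a finite sequence of draws. Each draw is a fresh sample from some law, conditioned to lie in a \emph{target} set. The laws, the targets and the time of stopping are determined by $V$ and the earlier draws. The \emph{record} of a search consists of the values drawn and a \emph{pattern}, which specifies the unconditioned law and the role of each draw. The \emph{output} is a subspace $U\le V$ computed from the record alone, without reference to $V$.

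\begin{lemma}\label{lem:search}
Suppose a search is given in each $V\in\mathcal V'$, and that:
\begin{enumerate}
\item the product of the probabilities of the targets is always at least $\Lambda^{-1}N^{-\dim U}$;
\item at most $\Pi$ patterns occur altogether;
\item for each pattern, independent \emph{unconditioned} draws form a possible record for some $V\in\mathcal V'$ with probability at most $\beta$.
\end{enumerate}
Then $\mathcal V'$ has cost at most $\Lambda\Pi\beta$.
\end{lemma}

\begin{proof}
For a record $\mathbf r$, let $P(\mathbf r)$ be the probability of its values under unconditioned draws with its pattern. Let $\omega(U)$ be the sum of $\Lambda P(\mathbf r)$ over the records with output $U$ that are possible for some $V\in\mathcal V'$. The total mass is at most $\Lambda\Pi\beta$. By (1), the search in $V$ produces a record $\mathbf r$ with output $U$ with probability at most $\Lambda P(\mathbf r)N^{\dim U}$. These probabilities sum to $1$, so $\omega$ is admissible.
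\end{proof}

\subsubsection*{Case 1: deleting coordinates increases the concentration}
Let $K_1\ge4$. Let $\mathcal V_1$ consist of those $V\in\mathcal V$ for which $\PP(X_S\in z+V)\ge K_1/N$ for some $z$ and some $S$ with $\abs S\ge n-s$.

Draw copies $Y_0,\dots,Y_b$ of $X_S$. The target is $z+V$ with the affine span of the earlier draws removed. By Lemma~\ref{lem:odl} that span has mass at most $\rho^{n-s-b}\le\tau<2/N$, so each target has probability at least $K_1/(2N)$. Output the $b$-dimensional space spanned by the $Y_i-Y_0$. The pattern is $S$, and Lemma~\ref{lem:search} with $\beta=1$ bounds the cost by $2^nN(2/K_1)^{b+1}$. Using \eqref{eq:N}, fix $K_1$ so that this is at most $(\eps/25)^n$.

All remaining $V$ satisfy
\begin{equation}\label{eq:stable}
R_V(S):=\PP(X_S-X'_S\in V)\le\max_z\PP(X_S\in z+V)<K_1/N\qquad(\abs S\ge n-s).
\end{equation}

\subsubsection*{Sampling in rounds}
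The other two cases use a common procedure. Its data are a set $S$, a random vector $Y\in\F_q^S$, a subspace $U_0\le V\cap\F_q^S$, and linearly independent vectors $h_1,\dots,h_b\in\F_q^{S^c}$. Consider the slices
\[
V_i:=\{z\in\F_q^S:z+h_i\in V\}.
\]
In round $i=1,\dots,b$ we draw copies $Y_{i,1},Y_{i,2},\dots$ of $Y$. After $j$ draws the current flat is $F=U_{i-1}+\aff(Y_{i,1},\dots,Y_{i,j})$, which is empty for $j=0$, and the next target is $V_i\setminus F$. The round ends once $\PP(Y\in F)$ reaches a prescribed positive level. Let $j_i\ge1$ be the number of draws, $F_i$ the final flat, and $U_i$ the subspace parallel to $F_i$. The output is
\[
U:=U_b+\langle Y_{i,1}+h_i:1\le i\le b\rangle\le V.
\]
By the choice of targets and the linear independence of the $h_i$,
\begin{equation}\label{eq:dim}
\dim U_i=\dim U_{i-1}+j_i-1,\qquad \dim U=\dim U_0+\sum_ij_i.
\end{equation}
In particular $\sum_ij_i\le n$, and there are at most $2^n$ sequences $(j_i)$.

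\subsubsection*{Case 2: few collisions}
The gain in this case comes from the following lemma.

\begin{lemma}[Heavy flats]\label{lem:flats}
For every integer $j_0\ge1$ and $0<\gamma<1$ there is $K_2\ge1$ such that the following holds for large $n$. Let $1\le N\le2/\tau$, and let $U\le\F_q^S$ satisfy $\PP(X_S-X_S'\in U)\le1/(K_2N)$. Suppose that either $j=1$, or $j\le j_0$ and $U$ has codimension at least $n/j_0$ in $\F_q^S$. Let $Y_1,\dots,Y_j$ be independent copies of $X_S$. Then, with probability at least $1-\gamma$, the flat $U+\aff(Y_1,\dots,Y_j)$ has mass less than $1/(4N)$ under the law of $X_S$.
\end{lemma}

Take $j_0=\lceil40/\delta\rceil\ge4n/b$. Choose a constant $\gamma$ with $(32K_1)^n\gamma^{b/2}\le(\eps/25)^n$, and let $K_2$ be given by the lemma. Put $S=[n-2b]$, and let $\mathcal V_2$ consist of those $V\in\mathcal V\setminus\mathcal V_1$ with $R_V(S)\le1/(K_2N)$.

Call $h\in\F_q^{S^c}$ \emph{heavy} if $\PP(X_S+h\in V)\ge1/(2N)$. Since $\PP(X\in V)\ge1/N$, \eqref{eq:stable} shows that $X_{S^c}$ is heavy with probability at least $1/(2K_1)$. It lies in a given subspace of dimension less than $b$ with probability at most $\rho^b=o(1)$. We can therefore draw linearly independent heavy vectors $h_1,\dots,h_b$ from the law of $X_{S^c}$, using targets of probability at least $1/(4K_1)$.

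Now run the rounds with $Y=X_S$, $U_0=0$ and level $1/(4N)$. Each target has probability at least $1/(4N)$. By \eqref{eq:dim} we may take $\Lambda=(16K_1)^n$. The pattern is $(j_i)$, so $\Pi=2^n$.

Call round $i$ \emph{regular} if $j_i=1$, or if $j_i\le j_0$ and $U_{i-1}$ has codimension at least $n/j_0$ in $\F_q^S$. By \eqref{eq:dim} this depends only on the pattern. At most $n/j_0\le b/4$ rounds have $j_i>j_0$. At most $b/4$ rounds have $j_i\ge2$ and start from codimension below $n/j_0$, since each of them lowers the codimension. So at least $b/2$ rounds are regular.

Fix a pattern and make the draws without conditioning. In a possible record, $U_{i-1}$ has the dimension prescribed by the pattern and lies in a member of $\mathcal V_2$. So in each regular round it satisfies the hypotheses of Lemma~\ref{lem:flats}, and $F_i$ has mass at least $1/(4N)$. Given the earlier draws, this has probability at most $\gamma$. Thus we may take $\beta=\gamma^{b/2}$, and $\mathcal V_2$ has cost at most $(\eps/25)^n$.

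\subsubsection*{Case 3: many collisions}
Let $\mathcal V_3$ be the rest of $\mathcal V$. Fix $V\in\mathcal V_3$ of codimension $k$, so that $R_V([n-2b])>1/(K_2N)$. As with the exceptional hyperplanes of \cite{TV07}, the failure of Case~1 now forces additive structure. We use this structure to arrange that most rounds consist of one draw, which is an almost period of the law of $X_S$. Such draws are rare.

\begin{lemma}[Almost periods]\label{lem:periods}
Let $V$ be a non-sparse subspace of codimension $k$, let $\abs S\ge n-s/2$, and let $U\le V\cap\F_q^S$. Let $r$ be the law of $X_S-X'_S$ in $\F_q^S/U$. For $0<\theta\le1/4$, the set $\Sigma:=\{g:r(g)\ge(1-2\theta)r(0)\}$ satisfies
\[
r(\Sigma)\le24\sqrt\theta+\frac2{q^kr(0)}+O((\alpha s)^{-1/2}).
\]
\end{lemma}

Let $0<\theta\le26^{-2}$ be a constant to be chosen. We build the search in three steps. By Fourier inversion,
\[
R_V(S)=\E_w\prod_{l\in S}a_l(w),\qquad a_l(w):=\abs{\E\chi(w_l\xi_l)}^2,
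\]
where $w$ is uniform in $V^\perp$. In particular $R_V(S)$ decreases as $S$ grows.

\emph{Step 1: the slices.} Start from $S=[n-4b]$. As long as adding some index of $[n-2b]$ to $S$ lowers $R_V(S)$ by more than $K_1/(bN)$, add it. By \eqref{eq:stable} there are fewer than $b$ additions. We end with a set $S$ and distinct indices $l_1,\dots,l_b\notin S$ such that
\[
R:=R_V(S)>\frac1{K_2N},\qquad R-R_V(S\cup\{l_i\})\le\frac{K_1}{bN}.
\]
Put $Y=X_S-X_S'$. By Cauchy--Schwarz, $\PP(Y+h\in V)\le R$ for every $h$. Let $\mu_i$ be the law of $(X-X')_{\{l_i\}}$ conditioned to be non-zero, an event of probability at least $\alpha$. The mean of $R-\PP(Y+h\in V)$ over $h\sim\mu_i$ is at most $K_1/(\alpha bN)=o(R)$. Draw $h_i$ from $\mu_i$ with the target
\[
\{h:\PP(Y+h\in V)\ge(1-\theta)R\},
\]
which has probability at least $1/2$ by Markov's inequality. The $h_i$ are linearly independent.

\emph{Step 2: the initial subspace.} Let $a=\prod_{l\in S}a_l$. Average \eqref{eq:stable} over the subsets of $S$ of size $\abs S-4b\ge n-s$. Since $4b/\abs S\ge\delta/4$, the arithmetic-geometric mean inequality gives $\E_wa^{1-\delta/4}\le K_1/N$. With $u=(2K_1K_2)^{-4/\delta}$ it follows that $\E_w[a1_{a<u}]\le1/(2K_2N)$, and hence $\E_w[a1_{a\ge u}]\ge1/(2K_2N)$.

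Take $t$ from Lemma~\ref{lem:lo}(iii) with $\kappa=\delta/50$, and let $\widetilde Y$ be a sum of $t$ independent copies of $Y$. Then
\[
\PP(\widetilde Y\in V)=\E_wa^t\ge\frac{2c_0}N,\qquad c_0:=\frac{u^{t-1}}{4K_2}.
\]
Draw copies of $\widetilde Y$, the target being $V$ with the linear span of the earlier copies removed. Stop when that span $U_0$ satisfies $\PP(\widetilde Y\in U_0)\ge c_0/N$. This takes $\dim U_0$ draws, each with a target of probability at least $c_0/N$.

Let $m$ be the codimension of $U_0$ in $\F_q^S$, and assume $D\ge2/c_0$. Lemmas~\ref{lem:odl} and~\ref{lem:lo}(iii), together with \eqref{eq:N}, give
\[
\max(q^{-m/(1+\kappa)},\rho^{m/\kappa})\ge c_0/N\ge\max(q^{-k},\rho^n).
\]
So $m\le(1+\kappa)k$ or $m\le\kappa n$. As $V$ is not sparse, $V+\F_q^S=\F_q^n$, so $V\cap\F_q^S$ has codimension $k$ in $\F_q^S$. Therefore
\begin{equation}\label{eq:gap}
\dim(V\cap\F_q^S)-\dim U_0=m-k\le\kappa n\le b/5.
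\end{equation}

\emph{Step 3: the rounds.} Run the rounds with these data and level $(1-2\theta)R$. The first target of each round has probability at least $1/(2K_2N)$. Every later target has probability at least $\theta R\ge\theta/(K_2N)$. By \eqref{eq:dim} and \eqref{eq:gap}, $\sum_i(j_i-1)\le b/5$. We may thus take
\[
\Lambda=(4K_2/c_0)^n\,\theta^{-b/5}.
\]
The pattern consists of $S$, the set $\{l_1<\dots<l_b\}$, $\dim U_0$ and $(j_i)$, so $\Pi=16^n$ suffices.

At least $4b/5$ rounds have $j_i=1$. In such a round, let $r$ be the law of $Y$ modulo $U_{i-1}$, which is determined by the pattern and the earlier draws. In a possible record, $U_{i-1}$ lies in some $V\in\mathcal V_3$ and
\[
R\ge r(0)\ge r(Y_{i,1})\ge(1-2\theta)R\ge1/(2K_2N).
\]
So $Y_{i,1}$ belongs to the set $\Sigma$ of Lemma~\ref{lem:periods}, and $q^kr(0)\ge D/(4K_2)$ by \eqref{eq:N}. The set $\Sigma$ does not depend on $V$. If $D\ge8K_2/\sqrt\theta$, an unconditioned draw therefore extends the earlier ones towards a possible record with probability at most $26\sqrt\theta$. By Lemma~\ref{lem:search}, $\mathcal V_3$ has cost at most
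\[
(64K_2/c_0)^n\,\theta^{-b/5}(26\sqrt\theta)^{4b/5}\le(64\cdot26\,K_2/c_0)^n\,\theta^{b/5}.
\]
Neither $K_2$ nor $c_0$ depends on $\theta$ or $D$. Fix $\theta$ so that this is at most $(\eps/25)^n$, and then fix $D=\max(2/c_0,8K_2/\sqrt\theta)$. This proves Proposition~\ref{prop:unsat}. \qed

\subsection{Subspaces of large codimension}

Let $\mathcal E:=(\mathcal S\cup\mathcal U)^c$. On $\mathcal E$, no $W_\ell$ with $\ell\le s$ is sparse or unsaturated, so $\pi(W_\ell)\le Dq^{-\codim W_\ell}+\tau$.

If $\codim W=c$, then $X_j\in W_j$ for exactly $c$ indices $j_1>\dots>j_c$, and $\codim W_{j_i}=j_i+i-1\ge c$. Fix this list. First reveal the unlisted columns of index above $s$, which must span $W_s$. Then reveal the listed columns of index above $s$, which must lie in that span. Finally reveal $X_s,\dots,X_1$ in order. The index $j_i$ contributes a factor of at most $Dq^{-s}+\tau$ if $j_i>s$, and at most $Dq^{-(j_i+i-1)}+\tau$ otherwise. Summing over each $j_i$ separately,
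\[
\PP(\mathcal E,\ \codim W=c)\le(2Dq^{-c}+nDq^{-s}+n\tau)^c\le(6Dq^{-c})^c+q^{-k_0c}+(3x)^c,
\]
where $3nDq^{-s}\le q^{-k_0}$ by \eqref{eq:k0}.

For $k<k_0\le c$ we have $\binom{k+1}2+c(c-k)\ge\binom{c+1}2$ and $q^kx=o(1)$. So \eqref{eq:Z} gives
\begin{align*}
q^{\binom k2}\E[Z_k;\ \mathcal E,\ \codim W\ge k_0]
&\le4q^{-\binom{k+1}2}\sum_{c\ge k_0}q^{kc}\bigl((6Dq^{-c})^c+q^{-k_0c}+(3x)^c\bigr)\\
&\le4\sum_{c\ge k_0}(6D)^cq^{-\binom{c+1}2}+8q^{-\binom{k_0+1}2}+O(x)\le e^{O(k_0)}y.
\end{align*}
With \eqref{eq:four}, \eqref{eq:b1}, \eqref{eq:b2} and \eqref{eq:b3}, this proves Proposition~\ref{prop:univ}(b). \qed

\section{Littlewood--Offord Estimates}\label{sec:lo}

Four lemmas remain to be proved. We need one standard fact about sumsets. Write $\ell\Sigma$ for the sum of $\ell$ copies of $\Sigma$.

\begin{lemma}\label{lem:growth}
Let $\Sigma=-\Sigma$ be a subset of a finite abelian group with $0\in\Sigma$. If $\ell\Sigma$ is not a subgroup, then $\abs{\ell\Sigma}\ge\ell\abs\Sigma/3$.
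\end{lemma}

\begin{proof}
We have $(\ell+1)\Sigma\ne\ell\Sigma$, so every word length up to $\ell$ with respect to $\Sigma$ occurs. Choose $g_i$ of length $3i$ for $0\le3i<\ell$. The sets $g_i+\Sigma$ are disjoint and lie in $\ell\Sigma$.
\end{proof}

\subsection{The Classical Estimates}

Part (ii) below is Hal\'asz's argument \cite{Hal}, used for hyperplanes over $\F_q$ in \cite{Map}.

\begin{proof}[Proof of Lemma~\ref{lem:lo}]
(i) If a partial sum has largest atom $\beta$, its other atoms are at most $\min(\beta,1-\beta)$. After one more summand the atoms are at most $(1-\alpha)\beta+\alpha(1-\beta)$. By induction they are at most $\frac12(1+(1-2\alpha)^t)$ after $t$ summands.

(ii) Let $\Gamma$ be the group of $w$ with $\chi(w\cdot H)=\{1\}$, so that $\abs\Gamma=[\F_q^m:H]$. Let $\zeta_l$ be the difference of two independent copies of the coordinate $\xi_l$ of $X$, and put
\[
\psi(w):=\sum_{l\in S}\bigl(1-\abs{\E\chi(w_l\xi_l)}^2\bigr)=\frac12\sum_{l\in S}\E\abs{1-\chi(w_l\zeta_l)}^2.
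\]
Then $\sqrt\psi$ is even and subadditive. With $\Sigma_v:=\{w\in\Gamma:\psi(w)\le v\}$, Fourier inversion gives
\[
\PP(X_S\in z+H)\le\frac1{\abs\Gamma}\sum_{w\in\Gamma}e^{-\psi(w)/2}=\frac1{\abs\Gamma}+\frac12\int_0^\infty\frac{\abs{\Sigma_v}-1}{\abs\Gamma}e^{-v/2}\,dv.
\]
The mean of $\psi$ over a non-trivial subgroup $\Gamma'\le\Gamma$ is
\[
\sum_{l\in S}\PP\bigl(\chi(w_l\zeta_l)\ne1\text{ for some }w\in\Gamma'\bigr)\ge\alpha t,
\]
by $\alpha$-density. So if $\Sigma_v\ne\{0\}$ and $\ell^2v<\alpha t$, then $\ell\Sigma_v$ is not a subgroup. Lemma~\ref{lem:growth} now gives $\abs{\Sigma_v}-1=O(\sqrt{v/(\alpha t)})\abs\Gamma$ for all $v>0$, and (ii) follows.

(iii) Further summands never increase the largest atom. Let $t_1=\lceil4/\kappa\rceil$. If $\alpha t_1\le1/2$, then (i) gives the bound $1-\alpha t_1/2\le e^{-2\alpha/\kappa}\le\rho^{1/\kappa}$. Otherwise (ii), applied to the hyperplane of vectors with sum zero, gives $1/q+O(\sqrt{t_1/t})$. For large $t$ this is at most $\eps^{1/\kappa}\le\rho^{1/\kappa}$ when $q\ge2\eps^{-1/\kappa}$, and at most $q^{-1/(1+\kappa)}$ for the finitely many other $q$.
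\end{proof}

\subsection{The Inverse Theorem}

Counting exceptional normal vectors by choosing them at random is Tikhomirov's inversion of randomness \cite{Tik}. High moments are used for this purpose over the reals in \cite{HSW}. Over $\F_q$, inequality \eqref{eq:dual} makes the computation short.

\begin{proof}[Proof of Lemma~\ref{lem:inverse}]
Fix $j$, $g$ and $T$ with $\abs T\le s$. Apply \eqref{eq:dual} to $s$ independent copies of $X_j|_{T^c}$, discarding the zero rows indexed by $T$. If a subspace of $\F_q^s$ contains no standard basis vector, a uniform vector orthogonal to it has $(1-1/q)s\ge s/2$ non-zero coordinates on average. So Lemma~\ref{lem:lo}(ii) allows $\beta=1/q+o(1)$ in \eqref{eq:full}. Since $s$ is even and $q^k\tau\le1$,
\[
\E_\Phi\abs{q^k\PP(\Phi X_j|_{T^c}=g)-1}^s\le s\Theta\beta^{\eps n/2}.
\]
There are at most $nq^k\Theta=e^{O(n)}$ triples $(j,g,T)$. Hence
\[
\E_\Phi\bigl[(1+\Delta^*)^s1_{\Delta^*>\eta}\bigr]\le(2/\eta)^s\,\E_\Phi(\Delta^*)^s\le e^{O(n)}\beta^{\eps n/2}.
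\]
There is thus a constant $q_0$ such that the left side is at most $\tau D^{-n}/\Theta$ when $q\ge q_0$. Both assertions follow for these $q$, as a semi-saturated subspace has $\Delta^*>\eta$.

Now let $q<q_0$. For $\alpha$-dense $\xi$ and $w\in\F_q^\times$ we have $\abs{\E\chi(w\xi)}^2\le1-\alpha(1-\cos(2\pi/p))\le e^{-2\alpha/q_0^2}$. Consider the expansion
\[
q^k\PP(\Phi X_j|_{T^c}=g)-1=\sum_{u\ne0}\E\chi\bigl(u\cdot(\Phi X_j|_{T^c}-g)\bigr).
\]
The terms for which $u^{\mathsf t}\Phi$ has more than $s$ non-zero coordinates outside $T$ contribute at most $q^ke^{-\alpha s/q_0^2}$. This is at most $\eta$, because $k=O(\sqrt L)$ and $L=O(\alpha s)$. Taking $T=\emptyset$, we see that every non-sparse subspace of codimension $k$ is saturated. So none is semi-saturated.

Let $a$ be the dimension of the span of those $u$ with $\abs{\supp u^{\mathsf t}\Phi}\le2s$. The expansion gives $\Delta^*\le q^a-1+\eta$. Thus $\Delta^*>\eta$ forces $a\ge1$ and $1+\Delta^*\le q^{2a}$. Linearly independent $u$ give independent uniform vectors $u^{\mathsf t}\Phi$, so $\PP(a=i)\le(q^k\Theta q^{2s-n})^i$. Since $k+4s\le\eps n/2$ and $1/q\le\rho$,
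\[
\E_\Phi\bigl[(1+\Delta^*)^s1_{\Delta^*>\eta}\bigr]\le\sum_{i\ge1}(\Theta q^{k+4s-n})^i\le2\Theta\,2^{-\eps n/2}\tau\le\tau/\Theta.\qedhere
\]
\end{proof}

\subsection{The Heavy Flats Lemma}

The idea is that light points cannot typically lie on heavy flats in linearly many independent directions. It is related to the edge-isoperimetric argument that bounds two-query locally decodable codes \cite{GKST}.

\begin{proof}[Proof of Lemma~\ref{lem:flats}]
Work in $\F_q^S/U$, of dimension $m$, and let $f$ be the law of $X_S$ there. Let $Z,Z_1,Z_2,\dots$ be independent with law $f$. Put $\sigma=1/(4j_0N)$ and $\gamma'=\gamma/j_0$. It suffices to show that, for $1\le l\le j$,
\begin{equation}\label{eq:layer}
\PP\Bigl(f\bigl(\aff(Z_1,\dots,Z_l)\setminus\aff(Z_1,\dots,Z_{l-1})\bigr)\ge\sigma\Bigr)\le\gamma'.
\end{equation}
Call $z$ \emph{light} if $0<f(z)\le\sigma/\sqrt{K_2}$. By hypothesis $\E f(Z)\le1/(K_2N)$. So for large $K_2$, the point $Z$ fails to be light with probability at most $4j_0/\sqrt{K_2}\le\gamma'/4$. This proves \eqref{eq:layer} for $l=1$.

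Suppose \eqref{eq:layer} fails for some $l\ge2$; then $m\ge n/j_0$. Take $t=\lfloor m/(2j_0)\rfloor$ independent $(l-1)$-tuples of samples from $f$, independent of $Z$, with affine spans $B_1,\dots,B_t$. Let $B$ be the affine span of all of them. The sets
\[
C_i(z):=\aff(B_i,z)\setminus B_i\qquad(z\notin B_i)
\]
partition the complement of $B_i$. Call $i$ \emph{fresh} if each point of the $i$th tuple lies outside the affine span of all points before it, in that tuple and in earlier ones.

All these spans have dimension at most $m/2$, and hence mass at most $\rho^{m/2}=o(1)$ by Lemma~\ref{lem:odl}. So for each $i$, with probability at least $\gamma'/2$, the index $i$ is fresh, $Z$ is light, $Z\notin B$ and $f(C_i(Z))\ge\sigma$. Fix the tuples so that the expected number of such $i$ is at least $\gamma't/2$. Let $\Omega$ be the set of light $z\notin B$ for which $f(C_i(z))\ge\sigma$ for at least $\gamma't/4$ fresh $i$. Then $f(\Omega)\ge\gamma'/4$.

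Discard the tuples that are not fresh and renumber the rest. Their points, together with any one point of $\Omega$, are affinely independent. From now on condition $Z$ to lie in $\Omega$, and put
\[
C_i:=C_i(Z),\qquad G_i:=\aff(B_1,\dots,B_i,Z),\qquad G_0:=\{Z\}.
\]
Affine independence gives $C_i\cap G_{i-1}=\{Z\}$. Also $G_i$ is a function of $C_i$, and a function of $G_{i-1}$. The Shannon entropies therefore satisfy
\[
\Ent(Z\mid C_i)=\Ent(G_{i-1}\mid C_i)\le\Ent(G_{i-1}\mid G_i)=\Ent(G_{i-1})-\Ent(G_i),
\]
and so $\sum_i\Ent(Z\mid C_i)\le\Ent(Z)$.

On the other hand $\E[f(C_i)/f(C_i\cap\Omega)]\le1/f(\Omega)$. By Jensen's inequality,
\[
\Ent(Z\mid C_i)=\E\log\frac{f(C_i\cap\Omega)}{f(Z)}\ge\E\log\frac{f(C_i)}{f(Z)}-\log\frac4{\gamma'}.
\]
Each $\log(f(C_i)/f(Z))$ is non-negative, and at least $\gamma't/4$ of them are at least $\log(\sigma/f(Z))$. Writing $h:=\E\log(\sigma/f(Z))$, we conclude that
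\[
\frac{\gamma't}4\,h-t\log\frac4{\gamma'}\le\Ent(Z)\le h+\log\frac1\sigma.
\]
Here $1/\sigma\le8j_0\eps^{-n}$ and $t\ge\lfloor n/(2j_0^2)\rfloor$. So for large $n$, $h$ is bounded in terms of $\eps$, $j_0$ and $\gamma$ alone. But $Z$ is light, so $h\ge\frac12\log K_2$. This is a contradiction for large $K_2$.
\end{proof}

\subsection{The Almost Periods Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:periods}]
If $f$ is the law of $X_S$ modulo $U$, then $r(0)-r(g)=\frac12\lVert f-f(\cdot+g)\rVert_2^2$. So $r\le r(0)$, and $\sqrt{r(0)-r(g)}$ is even and subadditive in $g$. Let $\ell=\lfloor1/(2\sqrt\theta)\rfloor\ge1/(4\sqrt\theta)$. Then $r\ge r(0)/2$ on $\ell\Sigma$, and hence $\abs{\ell\Sigma}\le2/r(0)$.

If $\ell\Sigma$ is not a subgroup, Lemma~\ref{lem:growth} gives $r(\Sigma)\le r(0)\abs\Sigma\le6/\ell\le24\sqrt\theta$.

If it is a subgroup, let $H$ be the sum of $V$ and the preimage of $\ell\Sigma$ in $\F_q^S$. This additive subgroup of $\F_q^n$ has index at least $q^kr(0)/2$. If $w\ne0$ and $\chi(w\cdot H)=\{1\}$, then $w\perp V$, since $V$ is closed under scalar multiplication. As $V$ is not sparse, $w$ has at least $s/2$ non-zero coordinates in $S$. Conditioning on $X'$ and applying Lemma~\ref{lem:lo}(ii),
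\[
r(\Sigma)\le\PP(X_S-X_S'\in H)\le\frac2{q^kr(0)}+O((\alpha s)^{-1/2}).\qedhere
\]
\end{proof}

The proof of Theorem~\ref{thm:main} is now complete.

\section{Singularity of complex matrices}

We deduce Theorem~\ref{thm:complex} using a theorem of Vu, Wood and Wood \cite[Theorem 1.1]{VWW}. Given a finite set $\Omega\subset\C$ and finitely many non-zero elements of $\mathbb Z[\Omega]$, there are infinitely many primes $p$ admitting a ring homomorphism $\mathbb Z[\Omega]\to\F_p$ that sends none of those elements to zero.

Suppose first that all entries take values in a finite set $\Omega$. Apply this theorem to the non-zero differences of elements of $\Omega$. The entries of the image of $A$ over $\F_p$ have atoms at most $1-\alpha$, and so are $\alpha$-dense because $p$ is prime. The image is singular whenever $A$ is. By Theorem~\ref{thm:main},
\[
\PP(A\text{ is singular})\le1-P_p(0)+C_\eps n(1-\alpha)^{(1-\eps)n},
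\]
and we let $p\to\infty$.

In general, generate each entry by taking $m$ independent samples from its law and selecting one uniformly. This does not change the law of $A$. Given the samples, the entries are independent and finitely supported. Fix $0<\alpha'<\alpha$. By the Glivenko--Cantelli theorem in the plane, with probability tending to $1$ as $m\to\infty$, all $n^2$ empirical laws have atoms at most $1-\alpha'$. Hence $A$ is singular with probability at most $C_\eps n(1-\alpha')^{(1-\eps)n}$. Letting $\alpha'\to\alpha$ finishes the proof. \qed

\end{document}
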